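\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Subgroups of $\Z_{n_1}\times\Z_{n_2}$ and the ternary divisor problem]
{On the average number of subgroups of $\Z_{n_1}\times\Z_{n_2}$ and the ternary divisor problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N37, 11N45, 11L07}
\keywords{subgroup, divisor problem, exponential sum, spacing problem, double large sieve}

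\begin{abstract}
Let $s(n_1,n_2)$ and $c(n_1,n_2)$ count the subgroups and the cyclic subgroups of $\Z_{n_1}\times\Z_{n_2}$. We prove the asymptotic formulas for their sums over $n_1,n_2\le x$ with the error term $O(x^{912/631+\varepsilon})$. The previous exponent was $139/96$. The problem is shown to be equivalent to the ternary divisor problem, and the main work is to prove $\Delta_3(x)\ll x^{281/631+\varepsilon}$, which improves Kolesnik's exponent $43/96$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Subgroups of $\Z_{n_1}\times\Z_{n_2}$ and divisor problems}

Let $\tau(n)$ and $\tau_3(n)$ count the ordered factorizations of $n$ into two and three factors. Write
$$D(x)=\sum_{n\le x}\tau(n),\qquad
\Delta_3(x)=\sum_{n\le x}\tau_3(n)-\mathop{\rm Res}_{s=1}\zeta^3(s)\frac{x^s}{s}.$$
The ternary divisor problem asks for the order of $\Delta_3(x)$. The conjectured exponent is $1/3$. The classical exponent $1/2$ was lowered in a series of papers, among them those of Atkinson ($37/75$) and Chen ($5/11$); see \cite[Chapter XII]{Ti}. In 1981 Kolesnik \cite{Ko} obtained
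\begin{equation}\label{Kol}
\Delta_3(x)\ll x^{43/96+\varepsilon},
\end{equation}
and the recent survey \cite{Zh2} records this as the best known bound.

A cyclic group of order $n$ has $\tau(n)$ subgroups. For the group $\Z_{n_1}\times\Z_{n_2}$, the number $s(n_1,n_2)$ of subgroups and the number $c(n_1,n_2)$ of cyclic subgroups are given by (see \cite{HHTW,NT})
\begin{equation}\label{sc}
\begin{aligned}
s(n_1,n_2)&=\sum_{d\mid(n_1,n_2)}\varphi(d)\tau(n_1/d)\tau(n_2/d),\\
c(n_1,n_2)&=\sum_{d\mid(n_1,n_2)}(\mu*\varphi)(d)\tau(n_1/d)\tau(n_2/d).
\end{aligned}
\end{equation}
Let $S^{(1)}(x)$ and $C^{(1)}(x)$ be the sums of these functions over $n_1,n_2\le x$. Let $S^{(2)}(x)$ and $C^{(2)}(x)$ be the same sums restricted to groups of rank two, that is, to $(n_1,n_2)>1$. Put $\mathcal F=\{S^{(1)},S^{(2)},C^{(1)},C^{(2)}\}$. For each $f\in\mathcal F$, Nowak and T\'oth \cite{NT} found constants $A_{r,f}$ such that
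$$E_f(x):=f(x)-x^2\sum_{r=0}^3A_{r,f}\log^rx$$
is $O(x^{1117/701+\varepsilon})$. T\'oth and Zhai \cite{TZ} reduced the exponent to $3/2$. Recently Zhai \cite{Zh1} reduced it to $139/96$ by means of the estimates behind \eqref{Kol}. He also proved $E_f(x)=\Omega(x^{4/3}\log x)$ and conjectured that $E_f(x)\ll x^{4/3+\varepsilon}$.

\subsection{Statements of results}

\begin{theorem}\label{T1}
For every $f\in\mathcal F$ we have $E_f(x)\ll x^{\frac{912}{631}+\varepsilon}$.
\end{theorem}

This rests on an improvement of \eqref{Kol}.

\begin{theorem}\label{T2}
We have $\Delta_3(x)\ll x^{\frac{281}{631}+\varepsilon}$.
\end{theorem}

\begin{remark}
For comparison,
\begin{gather*}
139/96=1.447916\cdots,\qquad 912/631=1.445324\cdots,\\
43/96=0.447916\cdots,\qquad 281/631=0.445324\cdots.
\end{gather*}
\end{remark}

The next result shows that $139/96$ cannot be lowered without improving \eqref{Kol}.

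\begin{theorem}\label{T3}
Let $f\in\mathcal F$ and $1/3\le\vartheta<1$. Then $E_f(x)\ll x^{1+\vartheta+\varepsilon}$ for all $\varepsilon>0$ if and only if $\Delta_3(x)\ll x^{\vartheta+\varepsilon}$ for all $\varepsilon>0$.
\end{theorem}

\begin{corollary}\label{C1}
For each $f\in\mathcal F$, Zhai's conjecture $E_f(x)\ll x^{4/3+\varepsilon}$ is equivalent to the conjecture $\Delta_3(x)\ll x^{1/3+\varepsilon}$.
\end{corollary}

\begin{remark}
These conjectures remain open. Our proof begins by differencing one of the three factors in Vorono\"{\i}'s formula, and the diagonal terms of this step rule out any exponent below $4/9$. We do not reach $4/9$. Theorem \ref{T2} covers about three quarters of the distance to it from $43/96$.
\end{remark}

\begin{remark}
The opening steps of the proof and the two-dimensional van der Corput method are classical; see \cite{GK,Ko}. They lead to a double sum depending on a short third variable $r$. Our gain comes from cancellation over $r$ after one or two further differencings. To detect it we combine Weyl's inequality with the double large sieve of Bombieri and Iwaniec \cite{BI}, as Fouvry and Iwaniec \cite{FI} did for monomial phases. Our phases are not monomials, so we need a spacing estimate for a general homogeneous function on a general lattice. We prove it by the self-improving duality argument of Robert and Sargos \cite{RS} and Huang \cite{Hu}, which Srivastava and Technau \cite{ST} have adapted to hypersurfaces with flat points. The passage from $E_f$ to sums involving $\tau_3$ is due to Zhai \cite{Zh1}. Theorem \ref{T3} comes from observing that it can be reversed.
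\end{remark}

Section 2 collects standard lemmas. Section 3 treats the spacing problem and the sum over $r$, and Section 4 applies the results to a family of oscillatory integrals. Theorem \ref{T2} is proved in Section 5, and the other results in Section 6.

\medskip
{\bf Notation.} We write $e(t)=e^{2\pi it}$, and $n\sim N$ for $N<n\le2N$. The constant $\varepsilon>0$ is small, $x$ is large, and $L=x^\varepsilon$. The relation $f\lesssim g$ means $f\ll L^Cg$ for an absolute constant $C$. A quantity is \emph{negligible} if it is $O_A(x^{-A})$ for every $A$.

A smooth function is \emph{tame} if it and each of its derivatives is $O(1)$ in the region considered. A \emph{weight} is a tame function supported in a fixed compact subset of its domain. The letter $w$ denotes a weight, not always the same one. Tame functions and weights may depend on all the parameters, provided the bounds are uniform.

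The dual of a lattice $\cM$ is $\cM^*$. For a finite family of real numbers, with repetitions allowed, $\cN(\Delta)$ is the number of ordered pairs of members differing by at most $\Delta$.

\section{Some preliminary lemmas}

\begin{lemma}\label{Vor}
For $1\ll N\ll x$ we have
$$\Delta_3(x)=\frac{x^{1/3}}{\pi\sqrt3}\sum_{n\le N}\frac{\tau_3(n)}{n^{2/3}}\cos\big(6\pi(nx)^{1/3}\big)+O(x^{2/3+\varepsilon}N^{-1/3}).$$
\end{lemma}

\begin{proof}
See \cite[Lemma 3]{IZ}, or \cite[\S12.4]{Ti} for the range that we use.
\end{proof}

\begin{lemma}\label{vdC}
If $\phi$ is real and $|\phi''|\asymp\lambda$ on an interval $I$ of length $O(K)$, where $K\ge1$, then $\sum_{k\in I}e(\phi(k))\ll K\lambda^{1/2}+\lambda^{-1/2}$.
\end{lemma}

\begin{proof}
See \cite[Theorem 2.2]{GK}.
\end{proof}

\begin{lemma}\label{osc}
Let $\phi$ be real and smooth on an interval $I$ of length $O(1)$, and let $U,Z\gg1$.

{\rm(i)} Let $h$ be smooth and supported in $I$. Suppose that on its support $h^{(j)}\ll U^j$ for $j\ge0$, $\phi^{(j)}\ll Z$ for $j\ge2$, and $|\phi'|\ge W$. Then for every $A>0$,
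$$\int h(z)e(\phi(z))\,dz\ll_A\big((U+Z^{1/2})/W\big)^A.$$

{\rm(ii)} Suppose that $\phi$ is tame, $|\phi''|\asymp1$, and $\phi'(z_0)=0$ for some $z_0\in I$. For a weight $w$ supported in $I$ we have
$$\int w(z)e(Z\phi(z))\,dz=Z^{-1/2}e(Z\phi(z_0))\,\widetilde w.$$
Here $\widetilde w$ is a tame function of $\log Z$ and of any parameters on which $w$ and $\phi$ depend tamely.
\end{lemma}

\begin{proof}
These are the standard non-stationary and stationary phase estimates. See \cite[Lemma 8.1]{BKY} and \cite{KPY}.
\end{proof}

\begin{lemma}\label{Weyl}
Let $\cL=\prod_{i\le n}N_i^{-1}\Z$, where $n\in\{1,2\}$ and $N_i\gg1$. Let $0<\eta\le1$, $Y=\prod N_i$ and $Q=\prod(1+\eta N_i)$. There is an even weight $\omega\ge0$, supported in $[-1,1]^n$, such that every function $A$ on $\cL$ supported in a fixed bounded set satisfies
$$\Big|\frac1Y\sum_{y\in\cL}A(y)\Big|^2\ll\frac1Q\sum_{q\in\cL}\omega\Big(\frac q\eta\Big)\frac1Y\sum_{y\in\cL}A(y+q)\overline{A(y-q)}.$$
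\end{lemma}

\begin{proof}
Fix a smooth $\chi\ge0$ supported in $[-\frac12,\frac12]^n$ and equal to $1$ near $0$. Then $\sum_{p\in\cL}\chi(p/\eta)\asymp Q$. Apply Cauchy's inequality to $\sum_y\sum_p\chi(p/\eta)A(y+2p)$ and expand the square. This gives the claim with $\omega(u)=Q^{-1}\sum_p\chi(p/\eta)\chi(p/\eta+u)$.
\end{proof}

\begin{lemma}\label{DLS}
Let $(t_i,t_i')$ and $(u_j,u_j')$ be finite families in $\R^2$ with $|t_i|\le T$, $|t_i'|\le T'$, $|u_j|\le U$ and $|u_j'|\le U'$. If $a_i,b_j\ll1$, then
$$\Big|\sum_{i,j}a_ib_je(t_iu_j+t_i'u_j')\Big|^2\ll(1+TU)(1+T'U')\,\cN_t(1/U)\,\cN_u(1/T),$$
where $\cN_t$ and $\cN_u$ refer to the families $(t_i)$ and $(u_j)$.
\end{lemma}

\begin{proof}
This is \cite[Lemma 2.4]{BI} in dimension two, with the spacing conditions on the second coordinates dropped.
\end{proof}

\begin{lemma}\label{count}
{\rm(i)} We have $\cN(A\Delta)\ll A\,\cN(\Delta)$ for $A\ge1$. For a union of $m$ families, $\cN(\Delta)\ll m\sum_{i\le m}\cN_i(\Delta)$.

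{\rm(ii)} Let $\cM\subset\R^2$ be a lattice of determinant $1/P$, and let $\mathcal B$ be a convex body symmetric about $0$. Either $\cM\cap\mathcal B$ lies on a line through $0$, or $|\cM\cap\mathcal B|\asymp P\,{\rm area}(\mathcal B)$.
\end{lemma}

\begin{proof}
If $n_j$ members lie in $[j\Delta,(j+1)\Delta)$, then $\cN(\Delta)\asymp\sum n_j^2$. So (i) follows from Cauchy's inequality. In (ii), the upper bound follows from Pick's theorem applied to the convex hull of $\cM\cap\mathcal B$. The lower bound is van der Corput's form of Minkowski's theorem.
\end{proof}

\section{A spacing problem}

\subsection{Values of a homogeneous function on a lattice}

Call a smooth function $g:\R\to\R$ \emph{admissible} if $g(0),g'(0)\ll1$, $g''$ is tame, and $|g''|\asymp1$. Its Legendre transform $g^*$, defined by $g^*(g'(z))=zg'(z)-g(z)$, is again admissible. A function with these properties on a bounded interval around $0$ will be extended to an admissible function without comment. Put
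\begin{equation}\label{G}
G(y)=y_1+\delta y_1g(y_2/y_1),\qquad\cS_C=[1/C,C]\times[-C,C].
\end{equation}

\begin{proposition}\label{spacing}
Fix $C\ge1$ and $\beta>0$. Let $g$ be admissible, and let $\delta>0$ be sufficiently small in terms of $C$, $\beta$ and the constants for $g$. Let $\cM$ be any lattice with at most $P$ nonzero points in $[-C,C]^2$. Then the numbers $G(y)$, $y\in\cM\cap\cS_C$, satisfy
$$\cN(\Delta)\ll\delta^{-1}P^\beta(P+\Delta P^2),$$
uniformly in $\delta$, $\cM$ and $\Delta>0$.
\end{proposition}

\begin{proof}
If the lattice points in $[-C,C]^2$ are collinear, those in $\cS_C$ have the form $jy_0$ with $1\le j\le P$. Their values under $G$ are $\gg1/P$ apart, so
\begin{equation}\label{collinear}
\cN(\Delta)\ll P+\Delta P^2.
\end{equation}
In the other case, Lemma \ref{count} allows us to assume that $\det\cM=1/P$, that $\Delta=1/P$, and that $P$ is large. Since $\cM$ has two independent vectors of bounded length, nonzero vectors of $\cM^*$ have length $\gg1$.

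The proposition is trivial for $\beta=1$. Assume it for some $\beta$, for all $C$ and $g$, and put $b=\beta/(1+2\beta)$. We shall deduce it with the exponent $b+\varepsilon_1$, for any $\varepsilon_1>0$. The infimum of the valid exponents must then be $0$, as required.

Let $Z=P^{1-b}$. Choose a weight $w\ge0$ on the half-plane $y_1>0$ with $w\ge1$ on $\cS_C$. By the positivity of Fej\'er's kernel,
\begin{equation}\label{Fejer}
\cN(1/P)\le\cN(1/Z)\ll\frac1Z\int_0^Z|\Phi(t)|^2dt,\qquad\Phi(t)=\sum_{y\in\cM}w(y)e(tG(y)).
\end{equation}
As $\Phi(t)\ll P$, the range $t\le2P^{\varepsilon_1}/\delta$ contributes $O(\delta^{-1}P^{1+b+\varepsilon_1})$.

Now let $t\sim U$, where $P^{\varepsilon_1}/\delta\le U\le Z$. Poisson summation and the substitution $y_2=y_1z$ give
$$\Phi(t)=P\sum_{n\in\cM^*}\iint y_1w(y_1,y_1z)\,e\big(y_1(t-n_1+\delta tg(z)-n_2z)\big)\,dz\,dy_1.$$
Let $C'$ be a large constant. If $|n-(t,0)|\ge C'\delta t$, integration by parts bounds the integral by $O_A(|n-(t,0)|^{-A})$. These terms contribute $O(1/P)$ in total. For the other terms we apply Lemma \ref{osc}(ii) in $z$ and then integrate by parts twice in $y_1$. The integral is
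\begin{equation}\label{cone}
\ll(\delta U)^{-1/2}\Big(1+\Big|t-n_1-\delta t\,g^*\Big(\frac{n_2}{\delta t}\Big)\Big|\Big)^{-2}.
\end{equation}

Write $n=(Uv_1,\delta Uv_2)$. Then $v$ runs over a lattice $\cM_1$ of determinant $1/P_1$, where
$$P_1=\delta U^2/P\le U.$$
The terms in \eqref{cone} have $v\in\cS_{C_1}$ for a constant $C_1$. The expression inside the absolute value has $t$-derivative $1+O(\delta)$. It vanishes at $t=n_1(1+\delta g_1(v_2/v_1))$, where $g_1$ is defined implicitly by
$$g_1(z)=(1+\delta g_1(z))\,g^*\Big(\frac z{1+\delta g_1(z)}\Big).$$
On bounded intervals $g_1=g^*+O(\delta)$, together with its derivatives. So $g_1$ is admissible for small $\delta$. Let $G_1$ be formed from $g_1$ as in \eqref{G}. We have shown that
$$\Phi(t)\ll\frac P{(\delta U)^{1/2}}\sum_{v\in\cM_1\cap\cS_{C_1}}\big(1+|t-UG_1(v)|\big)^{-2}+\frac1P.$$
If $\cN_1$ refers to the numbers $G_1(v)$, it follows that
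$$\int_U^{2U}|\Phi(t)|^2dt\ll\frac{P^2}{\delta U}\,\cN_1(1/U)+1.$$

If the points of $\cM_1$ in $[-C_1,C_1]^2$ are collinear, there are $O(U)$ of them, and \eqref{collinear} gives $\cN_1(1/U)\ll U$. Otherwise there are $O(P_1)$ of them, and our assumption gives $\cN_1(1/U)\ll\delta^{-1}P_1^{1+\beta}$. Hence the range $t\sim U$ contributes
$$\ll\delta^{-1}\big(P^2/Z+P(Z^2/P)^\beta\big)\ll\delta^{-1}P^{1+b}$$
to \eqref{Fejer}. Summing over $O(\log P)$ values of $U$ completes the proof.
\end{proof}

\subsection{A large sieve inequality}

In this subsection and in Section 4, all size parameters lie between two fixed powers of $x$. Fix $a>0$ and $C>1$. Let $\Omega\ge1$ and $1\le J\le R/L$. We always write $\varrho=r/R$. Define
$$\mathfrak g(t,t')=\frac1R\sum_{R/C\le r\le CR}e(t\varrho^{-a}+t'\varrho^a)$$
and
\begin{equation}\label{E}
\cE(P,X)=\min\Big\{1,\ \frac1{J^2}+\Big(1+\frac{\Omega J}R\Big)\Big(1+\frac X{R^2}\Big)\Big(\frac1P+\frac R{JX}\Big)\Big\}^{1/4}.
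\end{equation}

\begin{proposition}\label{sieve}
Let $(t_i,t_i')$ be a family of $O(P)$ points with $t_i\lesssim X$ and $t_i'\lesssim\Omega$. Suppose that for some $A\gg1$ we have $\cN_t(\Delta)\lesssim A(P+P^2\Delta/X)$ whenever $\Delta\ge1$. Then
$$\sum_i|\mathfrak g(t_i,t_i')|\lesssim A^{1/4}P\,\cE(P,X).$$
\end{proposition}

\begin{proof}
The bound $O(P)$ is trivial. Put $u_{\pm}(r,j)=(\frac{r+j}R)^{\pm a}-(\frac{r-j}R)^{\pm a}$, so that $u_\pm\ll j/R$. Cauchy's inequality and Lemma \ref{Weyl} with $\eta=J/R$ give
\begin{equation}\label{AD}
\Big(\sum_i|\mathfrak g(t_i,t_i')|\Big)^2\lesssim\frac{P^2}J+\frac P{RJ}\max_{1/2\le J_1\le J}|\mathcal W(J_1)|,
\end{equation}
where, with certain bounded coefficients,
$$\mathcal W(J_1)=\sum_i\sum_{r\asymp R}\sum_{j\sim J_1}a_ib_{r,j}\,e\big(t_iu_-(r,j)+t_i'u_+(r,j)\big).$$

We need the spacing of $u_-$. Write
$$u_-(r,j)=-\frac{2aJ_1}R\,\Gamma(v)^{-1/a},\qquad v=(r/R,j/J_1).$$
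The function $\Gamma$ is homogeneous of degree one, and $\Gamma(1,z)=z^{-1/a}+O(L^{-2})$ together with its derivatives. Cover the range of $v_2/v_1$ by $O(L)$ intervals $|z-z_0|\le1/L$. On each of them use the linear coordinates
$$y_1=\nabla\Gamma(1,z_0)\cdot v,\qquad y_2=L(v_2-z_0v_1).$$
Then $\Gamma$ has the form \eqref{G} with $\delta=L^{-2}$, and a bounded square contains $O(RJ_1)$ lattice points. By Proposition \ref{spacing} and Lemma \ref{count}(i), the numbers $u_-(r,j)$ satisfy
$$\cN_u(1/X)\lesssim RJ_1+\frac{(RJ_1)^2}{1+XJ_1/R}.$$
(This is trivial if $XJ_1\le R$.) Hence $(1+XJ_1/R)\,\cN_u(1/X)\lesssim J_1^2(X+R^2)$. Lemma \ref{DLS} now gives
$$|\mathcal W(J_1)|^2\lesssim\Big(1+\frac{\Omega J_1}R\Big)J_1^2(X+R^2)\,A\Big(P+\frac{P^2R}{J_1X}\Big).$$
The right side increases with $J_1$. Inserting it in \eqref{AD} proves the proposition.
\end{proof}

\section{A family of oscillatory integrals}

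We keep $a,R,J,\Omega$ and $\cE$ from Section 3.2. Fix $\nu>0$, $m\in\{2,3\}$ and a compact interval $I$. Let $A_1,A_2,B$ be real tame functions on $I$. For $\xi\in\R^2$ put
$$A_\xi=\xi_1A_1+\xi_2A_2,\qquad f_\xi=|B|^\nu A_\xi.$$
We assume that
\begin{equation}\label{H1}
|B|+|B'|\gg1,\qquad|A_\xi|+|A_\xi'|\gg|\xi|\qquad\text{on }I,
\end{equation}
and that, for each fixed $c>0$,
\begin{equation}\label{H2}
|f_\xi'|+\dots+|f_\xi^{(m)}|\gg_c|\xi|\qquad\text{wherever }|B|\ge c.
\end{equation}
For each $\xi$, let $w_\xi$ be a weight on $(0,\infty)^2\times{\rm int}\,I$ and let $\phi_\xi$ be real and tame. Define
\begin{multline}\label{I}
\cI_\xi=\frac1R\sum_r\iint w_\xi(\varrho,u,z)\,e\big(\Omega\varrho^a\phi_\xi(u,z)\big)\\
\times e\Big(X\varrho^{-a}\big(u^{-1/\nu}B(z)-uA_\xi(z)\big)\Big)\,du\,dz.
\end{multline}

\begin{proposition}\label{main}
Let $\cM$ be a lattice of determinant $1/P$ whose nonzero vectors have length $\ge1/V$. If $X\ge L^{100}$ and $\Omega\ll X^{1/3}$, then
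$$\sum_{\xi\in\cM,\ |\xi|\asymp1}|\cI_\xi|\lesssim\frac1X\Big(P\,\cE(P,X)+PX^{-1/3}+VX^{(m-2)/6}\Big).$$
\end{proposition}

The proof occupies the rest of this section. Whenever we use Lemma \ref{osc}(i), the factor $e(\Omega\varrho^a\phi_\xi)$ is regarded as part of the amplitude.

\subsection{A partition of the interval}

By \eqref{H1}, the Wronskian of $A_1,A_2$ has absolute value $\asymp1$. So $A_\xi''=a_1A_\xi'+a_0A_\xi$ with tame functions $a_0,a_1$ independent of $\xi$. With $\lambda=\nu B'/B$, it follows that
\begin{equation}\label{ODE}
f_\xi''=p_1f_\xi'+p_0f_\xi,\qquad p_1=a_1+2\lambda,\quad p_0=a_0-a_1\lambda+\lambda'-\lambda^2.
\end{equation}
The function $\cD=B^2p_0$ is tame, and $\cD=-\nu(\nu+1)B'^2+O(|B|)$. Hence $|\cD|\gg1$ where $|B|$ is less than a small constant.

At any other point, choose a unit vector $\xi$ for which $f_\xi'$ vanishes there. At that point $f_\xi''=p_0f_\xi$ and $f_\xi'''=(p_0p_1+p_0')f_\xi$. So \eqref{H2} shows that throughout $I$,
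$$|\cD|\gg1\quad(m=2),\qquad|\cD|+|\cD'|\gg1\quad(m=3).$$
In both cases $|B|+|\cD|\gg1$ and $|B\cD|+|(B\cD)'|\gg1$. Consequently each set $\{|B\cD|\le\beta\}$ is covered by $O(1)$ intervals of length $O(\beta)$.

Put $\beta_0=L^2X^{-1/3}$. A smooth partition of unity, independent of $\xi$, divides the $z$-integral among $\lesssim1$ intervals of the following kinds. The cutoff attached to an interval of length $\ell$ has $j$-th derivative $O(\ell^{-j})$.
\begin{itemize}
\item[(a)] The length is $\asymp\beta/L$ and $|B\cD|\asymp\beta$, for some $\beta\ge\beta_0$.
\item[(b)] The length is $\asymp\beta_0$, $\cD\ll\beta_0$ and $|B|\asymp1$. This occurs only if $m=3$.
\item[(c)] The length is $\asymp\beta_0$ and $B\ll\beta_0$.
\end{itemize}
We treat one interval at a time. We denote its centre by $z_0$ and still write $\cI_\xi$ for its contribution to \eqref{I}.

\subsection{Intervals of the first kind}

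Let $b=|B(z_0)|$ and $\kappa=|\cD(z_0)|$, so that $b,\kappa\ll1$ and $b\kappa\gg\beta_0$. Put
$$\ell=b\kappa/L,\qquad\delta=\kappa^3/L^2,\qquad X'=bX,\qquad P'=b\kappa^2P.$$
Then $\delta X'\gg L^4$.

In the variable $v=(z-z_0)/\ell$, the equation \eqref{ODE} has coefficients $\ell p_1=O(1/L)$ and $\ell^2p_0=\delta(\pm1+O(1/L))$. Its solutions with initial data $(1,0)$ and $(0,1)$ at $v=0$ are therefore
$$1+\delta\big(\pm v^2/2+O(1/L)\big)\qquad\text{and}\qquad v+O(1/L).$$
All these estimates may be differentiated. We take the second solution as a new variable and again call it $v$. The first solution becomes $1+\delta g(v)$ with $g$ admissible. Thus
$$f_\xi=b^{\nu+1}h(v),\qquad h(v)=y_1+\delta\big(y_1g(v)-y_2v\big),$$
where
$$y_1=\frac{A_\xi(z_0)}b,\qquad y_2=-\frac{\ell}{\delta b}\big(A_\xi'+\lambda A_\xi\big)(z_0).$$
By \eqref{H1}, the point $y=(y_1,y_2)$ runs over a lattice $\cM'$ of determinant $\asymp\ell/(\delta b^2P)=L/P'$.

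Changing the signs of $B$, $A_\xi$ and $\phi_\xi$ and conjugating if necessary, we may suppose that $B<0$ on the interval. Replace $u$ by $u(|B|/b)^\nu$. The phase in the second line of \eqref{I} becomes
\begin{equation}\label{phase}
-X'\varrho^{-a}\big(u^{-1/\nu}+uh(v)\big),
\end{equation}
and the Jacobian is $\ell$ times a tame function. We have $\Omega\ll X^{1/3}\ll(Xb\kappa)^{1/2}$. So, with the factor $\ell$ removed, the $j$-th derivatives of the amplitude in $u$ and in $v$ are respectively
$$\ll\Omega^j\ll X'^{j/2}\qquad\text{and}\qquad\ll(1+\Omega\kappa/L)^j\ll(\delta X')^{j/2}.$$

We now use Lemma \ref{osc}(i) repeatedly. Integration in $v$ shows that $\cI_\xi$ is negligible unless $y_2\ll1+|y_1|$. In that case $h(v)=y_1+O(\delta(1+|y_1|))$, and integration in $u$ shows that $\cI_\xi$ is negligible unless $y\in\cS_C$ for a suitable constant $C$.

For such $y$, define $v_0$ by $g'(v_0)=y_2/y_1$, and let $u_0(v)$ be the stationary point of \eqref{phase} in $u$. With a negligible error we may insert smooth cutoffs, first in $v$ and then in $u$, to the region
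\begin{equation}\label{region}
|v-v_0|\le L(\delta X')^{-1/2},\qquad|u-u_0(v)|\le LX'^{-1/2}.
\end{equation}
These cutoffs do not depend on $r$. The area of the region, multiplied by $\ell$, is $\lesssim\kappa^{-1/2}X^{-1}$. On the region,
$$h(v)=G(y)+O(L^2/X'),\qquad G(y)=y_1-\delta y_1g^*(y_2/y_1).$$
So \eqref{phase} equals $t\varrho^{-a}$, where $t$ is independent of $r$ and
\begin{equation}\label{t}
t=c_\nu X'G(y)^{1/(\nu+1)}+O(L^2)
\end{equation}
for a constant $c_\nu\ne0$.

Move the sum over $r$ inside the integral, and remove the weight by Fourier inversion in the variable $\varrho^a$. Apart from a negligible error, we obtain
$$\cI_\xi\lesssim\kappa^{-1/2}X^{-1}|\mathfrak g(t_\xi,t_\xi')|$$
for some $t_\xi$ satisfying \eqref{t} and some $t_\xi'\ll L\Omega$.

Suppose first that the points of $\cM'$ in $[-C,C]^2$ are collinear. Then only $O(V)$ vectors $\xi$ remain. They contribute $\lesssim V\kappa^{-1/2}X^{-1}$. This is acceptable, since $\kappa\gg1$ for $m=2$ and $\kappa\gg X^{-1/3}$ for $m=3$.

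Otherwise the square contains $O(P')$ points of $\cM'$. Proposition \ref{spacing} and \eqref{t} give
$$\cN_t(\Delta)\lesssim\kappa^{-3}(P'+P'^2\Delta/X')\qquad(\Delta\ge1).$$
Also $\cE(P',X')\ll(b\kappa^2)^{-1/4}\cE(P,X)$ by \eqref{E}. By Proposition \ref{sieve}, the contribution is
$$\lesssim\kappa^{-1/2}X^{-1}\kappa^{-3/4}P'\,\cE(P',X')\ll b^{3/4}\kappa^{1/4}\frac PX\,\cE(P,X),$$
which is again acceptable.

\subsection{The remaining intervals}

On an interval of kind (b), replace $u$ by $u|B|^\nu$. The phase becomes $X\varrho^{-a}(\pm u^{-1/\nu}-uf_\xi(z))$. By \eqref{ODE}, $f_\xi''\ll|f_\xi'|+\beta_0$.

If $|f_\xi'(z_0)|\ge L\beta_0^2$, it follows that $|f_\xi'|\asymp|f_\xi'(z_0)|$ on the interval. In the variable $(z-z_0)/\beta_0$, the first derivative of the phase then has size $W=X\beta_0|f_\xi'(z_0)|\ge L^7$, and the higher derivatives are $O(W)$. Lemma \ref{osc}(i) with $U=L^2$ shows that $\cI_\xi$ is negligible.

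By \eqref{H1} and Lemma \ref{count}(ii), there remain $\lesssim PX^{-2/3}+V$ vectors $\xi$. For each of them, and each $z$, Lemma \ref{osc}(i) confines $u$ to an interval of length $O(LX^{-1/2})$. Thus $\cI_\xi\lesssim X^{-5/6}$, and the total is $\lesssim PX^{-3/2}+VX^{-5/6}$.

On an interval of kind (c), Lemma \ref{osc}(i) lets us restrict \eqref{I} to the set where both partial derivatives of $u^{-1/\nu}B-uA_\xi$ are $O(LX^{-1/2})$. On this set
\begin{equation}\label{grad}
u^{-1-1/\nu}B+\nu A_\xi\ll LX^{-1/2},\qquad u^{-1-1/\nu}B'-A_\xi'\ll LX^{-1/2}.
\end{equation}
The set is empty unless $A_\xi(z_0)\ll\beta_0$, which leaves $\lesssim PX^{-1/3}+V$ vectors $\xi$. For these, \eqref{H1} gives $|A_\xi'|\asymp|B'|\asymp1$ on the interval.

Eliminating $u$ from \eqref{grad} gives $BA_\xi'+\nu B'A_\xi\ll LX^{-1/2}$. The left side has derivative $(1+\nu)B'A_\xi'+O(\beta_0)$, so $z$ lies in an interval of length $O(LX^{-1/2})$. For each $z$, the second condition in \eqref{grad} restricts $u$ in the same way. Hence $\cI_\xi\lesssim1/X$, and the total is $\lesssim PX^{-4/3}+V/X$. Proposition \ref{main} follows. \qed

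\section{Proof of Theorem \ref{T2}}

Throughout this section $\theta=281/631$.

\subsection{Reduction to a triple sum}

Average Lemma \ref{Vor} smoothly over truncation points $\asymp x^{2-3\theta}$. Write $n=n_1n_2n_3$ and insert a smooth dyadic partition in each factor. Let $k$ be the factor with the longest range and $m$ the product of the other two. We obtain
$$\Delta_3(x)\lesssim x^\theta+\max x^{1/3}N^{-2/3}|S|,\qquad S=\sum_{m,k}a_mw\Big(\frac mM,\frac kK\Big)e\big(3(xmk)^{1/3}\big),$$
where $w$ is a weight on $(0,\infty)^2$, $a_m\lesssim1$, $N=MK\ll x^{2-3\theta}$ and $K\gg N^{1/3}$. Put
$$T=(xN)^{1/3}\ll x^{1-\theta},\qquad W=Tx^{-\theta}.$$
It suffices to prove $S\lesssim N/W$, and we may assume $W\ge1$. Lemma \ref{vdC} gives $S\lesssim N(T^{1/2}/K+T^{-1/2})$. Since $W\ll T^{1/2}$, we may also assume
\begin{equation}\label{Kmax}
K\le WT^{1/2}.
\end{equation}

We have $W^2/K\ll x^{4/3-3\theta}=x^{-5/1893}$. Apply Cauchy's inequality in $m$, and Lemma \ref{Weyl} in $k$ with $\eta=W^2/K$. A smooth dyadic partition of the shift gives
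$$|S|^2\lesssim\frac N{W^2}\Big(N+\max_{1\ll H\ll W^2}|S_H|\Big),$$
where
$$S_H=\sum_{m,h,k}w\Big(\frac mM,\frac hH,\frac kK\Big)e\Big(3(xm)^{1/3}\big((k+h)^{1/3}-(k-h)^{1/3}\big)\Big).$$
So we must show $S_H\lesssim N$. Define
$$\alpha=\frac HK,\qquad F=\alpha T,\qquad R=\frac FM,\qquad Y=HK,\qquad\cL=H^{-1}\Z\times K^{-1}\Z,$$
and
$$\psi(y)=2\Big(\frac{(y_2+\alpha y_1)^{1/3}-(y_2-\alpha y_1)^{1/3}}\alpha\Big)^{3/2}.$$
Then $\alpha\ll x^{-5/1893}$, and $F\gg x^{1/6}$ by \eqref{Kmax}. The function $\psi$ is exactly homogeneous of degree $1/2$. On compact subsets of $(0,\infty)^2$ we have, together with all derivatives,
\begin{equation}\label{psi}
\psi(y)=2(2/3)^{3/2}y_1^{3/2}y_2^{-1}+O(\alpha^2).
\end{equation}

Apply Poisson summation in $m$. With $m=Mu$, $y=(h/H,k/K)$ and $\varrho=r/R$, the integral of frequency $r$ has the phase
$$F\big(3u^{1/3}(\psi(y)/2)^{2/3}-\varrho u\big).$$
Its stationary value is $F\varrho^{-1/2}\psi(y)$. By Lemma \ref{osc}, $S_H$ differs by a negligible amount from $YF^{1/2}\Theta$, where
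\begin{equation}\label{Theta}
\Theta=\frac1{RY}\sum_r\sum_{y\in\cL}w(\varrho,y)\,e\big(F\varrho^{-1/2}\psi(y)\big)
\end{equation}
and $w$ is a weight on $(0,\infty)^3$. Theorem \ref{T2} is thus reduced to the estimate
\begin{equation}\label{goal}
\Theta\lesssim1/\sigma,\qquad\sigma:=YF^{1/2}/N.
\end{equation}
As $\Theta\ll1$, we assume $\sigma\ge1$.

\subsection{The differenced sums}

For $q\in\cL$ let $\nabla_q\psi(y)=\psi(y+q)-\psi(y-q)$. Let $\Theta_q$ and $\Theta_{q,v}$ denote sums of the form \eqref{Theta} with $\psi$ replaced by $\nabla_q\psi$ and $\nabla_q\nabla_v\psi$. Their weights may depend on $q$ and $v$.

\begin{lemma}\label{diff}
Let $1\le J\le R/L$, and let $q\in\cL$ satisfy $0<|q|\ll\eta_0$. In each part below assume that $X\ge L^{100}$ and $X\eta_0^3\ll1$, and take $\Omega=1+X\eta_0^2$ in \eqref{E}.

{\rm(i)} With $X=F|q|$, we have
$$\Theta_q\lesssim\frac XY\Big(\cE(X^2/Y,X)+X^{-1/3}\Big)+\frac1H.$$

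{\rm(ii)} With $\eta\ll\eta_0$, $X=F|q|\eta$ and $P=Y\eta^2$, we have
$$\sum_{v\in\cL,\ |v|\sim\eta}|\Theta_{q,v}|\lesssim\frac1H\Big(1+\frac XK\Big)\Big(P\,\cE(P,X)+PX^{-1/3}+K\eta X^{1/6}\Big).$$
\end{lemma}

\begin{proof}
Let $j=1$ in (i) and $j=2$ in (ii). Put $p=q/|q|$, and write $\partial_p$ for the directional derivative. By Taylor's formula, $F$ times the differenced function equals
$$X(\Psi+\eta_0^2\Psi_2+\eta_0^4\Psi_4),\qquad
\Psi=\begin{cases}2\partial_p\psi,&j=1,\\4\partial_p\partial_{v/\eta}\psi,&j=2.\end{cases}$$
The three functions are tame. Moreover $\Psi$ and $\Psi_2$ are homogeneous, of degrees $\frac12-j$ and $-\frac32-j$. Since $X\eta_0^4\ll1$, the term with $\Psi_4$ can be absorbed in the weight. Note also that $\Omega\ll X^{1/3}$.

Apply Poisson summation in $y$. The frequencies are $n\in\cL^*=H\Z\times K\Z$. Substitute
$$y=\varrho^{-1/3}u\,(z,1)\quad(j=1),\qquad y=\varrho^{-1/5}u^{-2/3}(z,1)\quad(j=2).$$
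By homogeneity, the term of frequency $n$ takes the form \eqref{I}, with $\phi_\xi$ coming from $\Psi_2$ and with the following data:
$$\begin{array}{c|ccccccc}
j&a&\nu&\xi&B(z)&A_\xi(z)&P&V\\ \hline
1&1/3&2&n/X&\Psi(z,1)&\xi_1z+\xi_2&X^2/Y&X/H\\
2&1/5&3/2&v/\eta&-(n_1z+n_2)/X&-\Psi(z,1)&Y\eta^2&K\eta
\end{array}$$
We show below that \eqref{H1} and \eqref{H2} hold with $m=j+1$ when $|n|\asymp X$. In particular $|\Psi(z,1)|+|\partial_z\Psi(z,1)|\gg1$, so $|\nabla\Psi|\asymp1$ by Euler's relation. Integration by parts then shows that the frequencies outside a range $|n|\asymp X$ are negligible. Part (i) follows from Proposition \ref{main}. For (ii) we apply that proposition for each fixed $n$, and note that there are $O((X/H)(1+X/K))$ frequencies with $|n|\asymp X$.

It remains to check the hypotheses. By \eqref{psi} and compactness, we may take $\psi=y_1^{3/2}y_2^{-1}$, and need only show that the left sides of \eqref{H1} and \eqref{H2} do not vanish for $z>0$ and $\xi\ne0$.

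Let $j=1$. Then $B=z^{1/2}(3p_1-2p_2z)$, so \eqref{H1} is clear. The polynomial $f_\xi=z(3p_1-2p_2z)^2(\xi_1z+\xi_2)$ is nonconstant and has only real zeros. Hence $(\log|f_\xi|)''<0$ wherever $f_\xi\ne0$, and $f_\xi'$, $f_\xi''$ cannot both vanish at such a point. Any zero of $f_\xi$ at which $B\ne0$ is simple. This proves \eqref{H2}.

Let $j=2$. Then $A_\xi=-4z^{-1/2}\Pi(z)$, where
$$\Pi(z)=\tfrac34p_1\xi_1-\tfrac32(p_1\xi_2+p_2\xi_1)z+2p_2\xi_2z^2.$$
The discriminant of $\Pi$ is
$$\tfrac32(p_1^2\xi_2^2+p_2^2\xi_1^2)+\tfrac34(p_1\xi_2-p_2\xi_1)^2\ge0.$$
If it vanishes, $\Pi$ is a nonzero monomial. So $\Pi$ has no multiple zero with $z>0$, and \eqref{H1} holds.

Suppose that $f_\xi'=f_\xi''=f_\xi'''=0$ at a point $z_0>0$ with $B(z_0)\ne0$. Then $\Pi(z_0)\ne0$ by \eqref{H1}. With $d=z_0B'(z_0)/B(z_0)$ we get
$$\frac{\Pi(z_0(1+s))}{\Pi(z_0)}=(1+s)^{1/2}(1+ds)^{-3/2}+O(s^4)\qquad(s\to0).$$
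The coefficients of $s$, $s^2$, $s^3$ on the right are
$$c_1=\frac{1-3d}2,\qquad c_2=\frac{15d^2-6d-1}8,\qquad c_3=\frac{1+3d+15d^2-35d^3}{16}.$$
Since $\Pi$ has degree at most two and non-negative discriminant, we must have $c_3=0$ and
$$c_1^2-4c_2=\tfrac34(1+2d-7d^2)\ge0.$$
If $d\le0$, then $16c_3\ge1+3d+15d^2>0$. If $d>0$, then
$$16c_3=5d(1+2d-7d^2)+(1-2d+5d^2)>0.$$
Both contradict $c_3=0$. This proves \eqref{H2}.
\end{proof}

\subsection{Completion of the proof}

For $A>0$ write $[A]=1893\log A/\log x$. Thus $[x^\theta]=843$. We ignore terms $O(1/\log x)$ in $[A]$, since they only affect implied constants. Define $t,b,l$ by
$$[T]=1050-t,\qquad[H]=414-2t-b,\qquad[K]=419-t+l.$$
Then $[N]=1257-3t$ and $[W]=207-t$. The conditions of Section 5.1, including \eqref{Kmax}, give
$$0\le t\le207,\qquad b\ge0,\qquad0\le l\le313.$$
Furthermore
\begin{align*}
[R]&=207-b,&[F]&=1045-l-2t-b,\\
[Y]&=833+l-3t-b,&[\sigma]&=98.5+0.5l-t-1.5b\ge0.
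\end{align*}
Put $\eta_1=\sigma Y^{-1/2}$ and $\eta_2=\sigma^2Y^{-1/2}$, so that
$$[\eta_1]=-318+0.5t-b,\qquad[\eta_2]=-219.5+0.5l-0.5t-2.5b.$$
Let $Q_i=(1+\eta_iH)(1+\eta_iK)$. Then $Q_1\ge\sigma^2$ and $Q_2\ge\sigma^4$. We prove \eqref{goal} in three cases.

\medskip
{\bf Case I:} $l\ge202$. Lemma \ref{vdC} in the variable $k$ gives $\Theta\ll F^{1/2}/K+F^{-1/2}$. This is enough, because
$$[\sigma F^{1/2}/K]=202-l-t-2b\le0,\qquad[\sigma F^{-1/2}]=l-424-b<0.$$

\medskip
{\bf Case II:} $28\le l<202$. Cauchy's inequality in $r$ and Lemma \ref{Weyl} with $\eta=\eta_1$ give
$$|\Theta|^2\ll\sigma^{-2}+\max_{0<|q|\ll\eta_1}|\Theta_q|.$$
Put $X_1=F\eta_1$ and $\sigma_1=X_1\eta_1^2=\sigma^2X_1/Y$. Then
$$[X_1]=727-l-1.5t-2b,\qquad[\sigma_1]=91-l-0.5t-4b.$$
From $[\sigma]\ge0$ we get $t+1.5b\le199.5$. Hence $[R]\ge74$ and
$$[F|q|]\ge[F/K]=626-2l-t-b\ge22.$$
Also $[X_1\eta_1^3]=-227-l-5b<0$. So Lemma \ref{diff}(i) applies with $\eta_0=\eta_1$ and $J=R^{2/3}$. Its bound increases with $X$, and therefore
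$$\sigma^2|\Theta|^2\lesssim1+\sigma_1\cE+\sigma_1X_1^{-1/3}+\sigma^2/H,\qquad\cE=\cE(X_1^2/Y,X_1).$$
Here $\sigma_1X_1^{-1/3}=(X_1\eta_1^3)^{2/3}\ll1$ and $[\sigma^2/H]=l-217-2b<0$.

It remains to show $\sigma_1\cE\ll1$, and we may assume $\sigma_1\ge1$. Then $t\le182-2l$, so $[X_1/R^2]=313-l-1.5t>0$. Also $[\sigma_1]\le63-4b$, so $\Omega\ll\sigma_1\ll R^{1/3}$. Hence \eqref{E} gives
$$\cE^4\ll R^{-4/3}+\frac Y{X_1R^2}.$$
This suffices, since $\sigma_1^4\ll R^{4/3}$ and
$$[\sigma_1^4YX_1^{-1}R^{-2}]=56-2l-3.5t-13b\le0.$$

\medskip
{\bf Case III:} $l<28$. By H\"older's inequality, $|\Theta|^4$ is bounded by the average over $r$ of the fourth power of the normalized sum over $y$. For each $r$ we apply Lemma \ref{Weyl} with $\eta_1$, then Cauchy's inequality in $q$, then Lemma \ref{Weyl} with $\eta_2$. We average over $r$ before taking absolute values. This gives
\begin{equation}\label{fourth}
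\sigma^4|\Theta|^4\ll1+\frac1{Q_1}\sum_{0<|q|\ll\eta_1}\ \sum_{0<|v|\ll\eta_2}|\Theta_{q,v}|.
\end{equation}
Split the inner sum into ranges $|v|\sim\eta$ with $1/K\ll\eta\ll\eta_2$. Put $X_2=F\eta_1\eta_2$ and $P_2=Y\eta_2^2=\sigma^4$, so that
$$[X_2]=507.5-0.5l-2t-4.5b,\qquad[P_2]=394+2l-4t-6b.$$
Now $[\sigma]\ge0$ gives $b\le75$. Thus
$$[F|q|\eta]\ge[F/K^2]=207-3l-b\ge48,\qquad[X_2\eta_2^3]\le l-151<0.$$
So Lemma \ref{diff}(ii) applies with $\eta_0=\eta_2$ and with $J$ defined by $[R/J]=42$.

The bound in that lemma increases with $\eta$. After multiplication by $|q|^{1/3}$ it also increases with $|q|$. For $0<u\ll1$ there are $O(uQ_1)$ nonzero $q\in\cL$ with $|q|\le u\eta_1$, so $\sum_q(\eta_1/|q|)^{1/3}\ll Q_1$. Hence \eqref{fourth} yields
\begin{equation}\label{last}
\sigma^4|\Theta|^4\lesssim1+\sigma_2\Big(\cE(P_2,X_2)+X_2^{-1/3}+\frac{K\eta_2X_2^{1/6}}{P_2}\Big),
\end{equation}
where $\sigma_2=P_2/H+P_2X_2/Y$ and $\Omega=1+X_2\eta_2^2$. We have
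$$[P_2/H]=-20+2l-2t-5b,\qquad[P_2X_2/Y]=[X_2\eta_2^2]=68.5+0.5l-3t-9.5b.$$
Therefore
\begin{equation}\label{s2}
[\sigma_2]\le68.5+0.5l-2t-5b.
\end{equation}
The last two terms in \eqref{last} are bounded, because $l<28$ and $t\le207$ give
$$[\sigma_2X_2^{-1/3}]\le-100+2l/3<0,\qquad[\sigma_2K\eta_2X_2^{1/6}/P_2]\le-41+t/6<0.$$
The quantities in \eqref{E} satisfy
\begin{gather*}
[1+\Omega J/R]\le26.5+0.5l,\qquad[1+X_2/R^2]\le93.5-0.5l,\\
[R/(JX_2)]=-465.5+0.5l+2t+4.5b\le-[P_2],\\
[J^{-2}]=-330+2b\le120-[P_2].
\end{gather*}
The last two inequalities use $l\le28$. It follows that
$$[\cE(P_2,X_2)]\le\tfrac14\big(120-[P_2]\big)=-68.5-0.5l+t+1.5b.$$
With \eqref{s2} this gives $\sigma_2\cE(P_2,X_2)\ll1$. So \eqref{goal} holds in all three cases. Since $\varepsilon$ is arbitrary, Theorem \ref{T2} follows. \qed

\section{Proofs of Theorems \ref{T1} and \ref{T3} and the corollary}

\subsection{Proof of Theorem \ref{T3}}

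Let $\mathcal A$ be the class of functions on $[1,\infty)$ which equal $x^2Q(\log x)+O(x^{1+\vartheta+\varepsilon})$ for some polynomial $Q$ and all $\varepsilon>0$. If $\Phi\in\mathcal A$ and $a_d\ll1$, then $\sum_{d\le x}a_d\Phi(x/d)$ also lies in $\mathcal A$. Indeed, the error terms sum to $O(x^{1+\vartheta+\varepsilon})$, and extending the sum of the main terms to all $d$ costs $O(x^{1+\varepsilon})$.

Put $\Sigma(x)=\sum_{\ell\le x}\ell D^2(x/\ell)$. By \eqref{sc},
$$S^{(1)}(x)=\sum_{d\le x}\mu(d)\Sigma(x/d),\qquad C^{(1)}(x)=\sum_{d\le x}\mu(d)S^{(1)}(x/d),$$
and
$$S^{(1)}(x)-S^{(2)}(x)=C^{(1)}(x)-C^{(2)}(x)=\sum_{\substack{n_1,n_2\le x\\(n_1,n_2)=1}}\tau(n_1)\tau(n_2).$$
Nowak and T\'oth \cite{NT} proved that the last sum is $x^2Q(\log x)+O(x^{4/3+\varepsilon})$ for a quadratic polynomial $Q$; see also \cite[Section 4]{Zh1}. So it lies in $\mathcal A$. By M\"obius inversion, each $f\in\mathcal F$ lies in $\mathcal A$ if and only if $\Sigma$ does.

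Following \cite[Section 5]{Zh1}, we express $\Sigma$ as a sum over one variable. Vorono\"{\i}'s bound $D(k)=k\log k+(2\gamma-1)k+O(k^{1/3+\varepsilon})$ gives
$$D^2(y)=\sum_{k\le y}\tau(k)\big(2D(k)-\tau(k)\big)=\sum_{k\le y}\big(2k\tau(k)(\log k+2\gamma-1)+b_k\big),$$
where $b_k\ll k^{1/3+\varepsilon}$. By symmetry among the three factors, $\sum_{k\mid n}\tau(k)\log k=\frac23\tau_3(n)\log n$. Put $\lambda(u)=u(\frac43\log u+4\gamma-2)$, which is positive for $u\ge1$. Then
\begin{align*}
\Sigma(x)&=\sum_{n\le x}\lambda(n)\tau_3(n)+\sum_{k\le x}b_k\Big(\frac{x^2}{2k^2}+O\Big(\frac xk\Big)\Big)\\
&=x^2Q_0(\log x)+\mathcal J(x)+O(x^{4/3+\varepsilon}),
\end{align*}
where $Q_0$ is a polynomial and $\mathcal J(x)=\int_1^x\lambda(u)\,d\Delta_3(u)$.

Theorem \ref{T2} and partial integration give $\mathcal J(x)\ll x^{3/2}$. Hence $\Sigma\in\mathcal A$ if and only if $\mathcal J(x)\ll x^{1+\vartheta+\varepsilon}$ for all $\varepsilon>0$. This bound follows from $\Delta_3(x)\ll x^{\vartheta+\varepsilon}$ by partial integration. The converse follows in the same way from
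$$\Delta_3(x)-\Delta_3(1)=\int_1^x\frac{d\mathcal J(u)}{\lambda(u)}.$$
Finally, if $f\in\mathcal A$, its polynomial must be the one in the definition of $E_f$, since $E_f(x)=o(x^2)$. This proves Theorem \ref{T3}. \qed

\subsection{Proofs of Theorem \ref{T1} and Corollary \ref{C1}}

Theorem \ref{T1} follows from Theorems \ref{T2} and \ref{T3} with $\vartheta=281/631$. Corollary \ref{C1} is the case $\vartheta=1/3$ of Theorem \ref{T3}. \qed

\end{document}
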